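\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}

\newtheorem*{thA}{Theorem A}
\newtheorem*{thB}{Theorem B}
\newtheorem*{thC}{Theorem C}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\G}{\Gamma}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rk}{rk}

\title[Finiteness of relative equilibria of point vortices]{Finiteness of relative equilibria of point vortices via valuations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

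\begin{abstract}
The vortex version of Smale's sixth problem asks whether $N$ point vortices in the plane have finitely many relative equilibria. Finiteness theorems were known for $N\leq 5$. We prove that, for every $N$, the answer is positive when the circulations lie outside an algebraic set of codimension at least two. For six vortices we prove finiteness for all circulations of the same sign. We also give a formula for the number of complex relative equilibria, counted with multiplicity, of $N$ vortices with general circulations. Its values for $N=3,4,5$ are $5$, $56$ and $1104$.
\end{abstract}

\maketitle

\section*{Introduction}

Point vortices were introduced by Helmholtz in 1858. If $N$ of them have positions $z_1,\dots,z_N\in\bC$ and nonzero real circulations $\G=(\G_1,\dots,\G_N)$, they move according to
$$\frac{d\bar z_i}{dt}=\frac{1}{2\pi\sqrt{-1}}\sum_{j\neq i}\frac{\G_j}{z_i-z_j}.$$
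A \emph{relative equilibrium} is a configuration which rotates rigidly with nonzero angular velocity. We count relative equilibria up to translations, rotations and dilations.

The sixth problem in Smale's list \cite{Sma98} asks whether the planar Newtonian $N$-body problem with positive masses has finitely many relative equilibria. The same question has been much studied for vortices. O'Neil \cite{ONe87} counted, for general admissible circulations, the configurations which are at rest or translate, and he bounded the number of collinear relative equilibria. Finiteness for four vortices was treated by Hampton and Moeckel \cite{HM09} and by Yu \cite{Yu23}. For five vortices, Yu and Zhu \cite{YZ21} proved finiteness outside a subvariety of codimension two, and for all circulations of the same sign. The first of these two statements is the counterpart of the theorem of Albouy and Kaloshin \cite{AK12} on five bodies. Some exceptions are unavoidable, since Roberts \cite{Rob99} found a continuum of relative equilibria of five vortices with mixed signs.

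As far as we know, both statements of Yu and Zhu were open for every $N\geq6$. We extend the first one to any number of vortices.

\begin{thA}
Let $N\geq 3$. If the circulations $\G$ admit infinitely many relative equilibria, then $\G$ is a common zero of two coprime quadratic forms with integer coefficients. The number of relative equilibria is finite for all $\G$ outside an algebraic set of codimension at least $2$.
\end{thA}

We extend the second one to six vortices. For a nonempty set $B$ of indices, put
$$\gamma_B=\sum_{i\in B}\G_i\qquad\mbox{and}\qquad L_B=\sum_{i,j\in B,\ i<j}\G_i\G_j.$$

\begin{thB}
Assume that $\gamma_B\neq0$ and $L_B\neq 0$ whenever $\#B\geq2$. If $3\leq N\leq 6$, the number of relative equilibria is finite. In particular, six vortices whose circulations have the same sign have finitely many relative equilibria. If $N=7$, finiteness holds unless, after a permutation of the indices,
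$$(\G_1+\G_2+\G_3+\G_4)\G_5=\G_6\G_7.$$
\end{thB}

Both theorems are proved for complex circulations and for the complex solutions of the equations (see Definition \ref{DEF:S}). We argue on a hypothetical curve of solutions and look at its points at infinity. This strategy is the one of \cite{HM09,AK12,Yu23,YZ21}. From \cite{AK12} we also take the use of $z$ and $\bar z$ as independent variables, and the idea of testing the curve against products of mutual distances. These works classify the possible degenerations, and the list grows quickly with $N$.

Two facts allow us to do without such a list. The first is that differentiating the energy along the curve attaches a quadratic relation among the circulations to each point at infinity (Proposition \ref{PROP:REL}). The second is that no mutual distance can tend to zero faster than the largest one tends to infinity (Proposition \ref{PROP:BOUND}). Theorem A comes from comparing the two. For Theorem B we show that the product of all the squared distances has no zeros on the curve.
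\medskip

Once finiteness is known, one can ask for the number of solutions. For permutations $\sigma,\tau\in\mathfrak S_N$, let $m(\sigma,\tau)$ be the largest size of a set of indices which meets each cycle of $\sigma$ and each cycle of $\tau$ at most once. Fixed points count as cycles.

\begin{thC}
Let $N\geq3$. For $\G$ in a dense Zariski open set, the number of complex relative equilibria, counted with multiplicity, is
$$\nu_N=\sum_{\sigma,\tau\in\mathfrak S_N}\sgn(\sigma\tau)\,m(\sigma,\tau).$$
For arbitrary nonzero circulations there are at most $\nu_N$ isolated complex relative equilibria.
\end{thC}

One finds $\nu_3=5$, $\nu_4=56$ and $\nu_5=1104$. The value $56$ agrees with the upper bound of O'Neil \cite{ONe07} for four vortices. The proof rests on the known relation between critical points of products of powers and Euler characteristics (see \cite{Sil96,Huh13}). We do not prove that all the multiplicities are $1$, and we leave open the finiteness for all positive circulations when $N\geq7$.
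\medskip

Section \ref{SEC:1} sets up the equations and derives the quadratic relations. Theorems A, B and C are proved in Sections \ref{SEC:2}, \ref{SEC:3} and \ref{SEC:4}. In Section \ref{SEC:5} we compare our results with the continuum of Roberts.


\section{Relative equilibria and valuations}
\label{SEC:1}

Throughout the paper $N\geq3$ and $\G\in(\bC^*)^N$. We write $\gamma$ and $L$ for $\gamma_B$ and $L_B$ when $B=\{1,\dots,N\}$. For $z,w\in\bC^N$ and $i\neq j$ we set
$$z_{ij}=z_i-z_j,\qquad w_{ij}=w_i-w_j,\qquad s_{ij}=z_{ij}w_{ij}.$$
Suppose that $\G$ is real and that $z$ rotates around the origin with angular velocity $\omega\neq0$. Then $z$ and $w=2\pi\omega\bar z$ satisfy
\begin{equation}
\label{EQ:RE}
w_i=\sum_{j\neq i}\frac{\G_j}{z_{ij}},\qquad z_i=\sum_{j\neq i}\frac{\G_j}{w_{ij}}\qquad (i=1,\dots,N).
\end{equation}
This system is symmetric in $z$ and $w$. It is invariant under $(z,w)\mapsto(cz,c^{-1}w)$ for $c\in\bC^*$, so we may normalize $z_{12}=1$.

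\begin{definition}
\label{DEF:S}
Let $U=\{(z,w)\,|\, z_{12}=1,\ s_{ij}\neq0\mbox{ for all }i\neq j\}$. We denote by $\cS_\G$ the subscheme of $U$ defined by \eqref{EQ:RE}. Its points are the {\bf complex relative equilibria}.
\end{definition}

Relative equilibria which are not similar give different points of $\cS_\G$. It is therefore enough to prove Theorems A and B for $\cS_\G$. Summing the equations with suitable weights gives
\begin{equation}
\label{EQ:SUMS}
\sum_i\G_iz_i=\sum_i\G_iw_i=0,\qquad \sum_i\G_iz_iw_i=L.
\end{equation}

\begin{remark}
\label{REM:CRIT}
Up to the factors $\G_i$, Equations \eqref{EQ:RE} express the vanishing of the partial derivatives of the multivalued function
$$\Phi=\sum_{i<j}\G_i\G_j\log s_{ij}-\sum_i\G_iz_iw_i.$$
This function is invariant under $\bC^*$ and $U$ is a slice for the action. Hence $\cS_\G$ is the critical scheme of $\Phi|_U$.
\end{remark}

We will often use the following consequence of the ultrametric inequality.

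\begin{lemma}
\label{LEM:ULTRA}
Let the $z_i$ and $w_i$ belong to a field with a non-archimedean absolute value, with all $s_{ij}\neq0$. Let $A$ be a set of at least two indices such that $|s_{ij}|=c$ for all pairs in $A$.
\begin{enumerate}[(a)]
\item There is $\lambda>0$ such that $|z_{ij}|=\lambda$ and $|w_{ij}|=c/\lambda$ for all pairs in $A$.
\item Let $j\notin A$. If $|s_{ij}|<c$ for two indices $i\in A$, then $|s_{kj}|=c$ for every other $k\in A$.
\end{enumerate}
\end{lemma}

\begin{proof}
If the values $|z_{ij}|$ on $A$ are not all equal, some triple in $A$ has $|z_{ij}|<|z_{ik}|=|z_{jk}|$. Then $|w_{ij}|>|w_{ik}|=|w_{jk}|$, which is impossible. This proves $(a)$.

For $(b)$, the inequality $|s_{ij}|<c$ implies $|z_{ij}|<\lambda$ or $|w_{ij}|<c/\lambda$. The first alternative forces $|z_{kj}|=\lambda$ for all $k\in A\setminus\{i\}$, and the second forces $|w_{kj}|=c/\lambda$ for these $k$. So the two given indices realize different alternatives, and both equalities hold for the remaining ones.
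\end{proof}

Until the end of Section \ref{SEC:3} we assume that $\cS_\G$ is infinite. We choose an irreducible curve in it and denote by $C$ its smooth projective model. The $z_i$, $w_i$ and $s_{ij}$ are rational functions on $C$. Each point $P\in C$ defines an absolute value $|f|=e^{-\ord_Pf}$, trivial on the constants, and a quadratic form with integer coefficients
$$Q_P=\sum_{i<j}\ord_P(s_{ij})X_iX_j.$$

\begin{proposition}
\label{PROP:REL}
The following properties hold:
\begin{enumerate}[(a)]
\item $\sum_{P\in C}Q_P=0$, and $Q_P\neq0$ for some $P$;
\item $Q_P(\G)=0$ for all $P\in C$.
\end{enumerate}
\end{proposition}

\begin{proof}
The sum vanishes because principal divisors have degree $0$. Suppose that every $Q_P$ is zero. By Lemma \ref{LEM:ULTRA}$(a)$ and $z_{12}=1$, the functions $z_{ij}$ and $w_{ij}$ have neither zeros nor poles, so they are constant. By \eqref{EQ:RE} the $z_i$ and $w_i$ are constant too, which is absurd.

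The form $d\Phi$ restricts to zero on $C$, and $\sum\G_iz_iw_i$ is constant on $C$ by \eqref{EQ:SUMS}. Hence $\sum_{i<j}\G_i\G_j\,ds_{ij}/s_{ij}=0$ on $C$. Taking the residue at $P$ gives $(b)$.
\end{proof}


\section{Finiteness outside codimension two}
\label{SEC:2}

Fix $P\in C$ and set
$$Z=\max|z_{ij}|,\qquad W=\max|w_{ij}|,\qquad T=ZW.$$
We call \emph{$z$-blocks} the classes of the equivalence relation $|z_i-z_j|<Z$, and \emph{$w$-blocks} those of the relation $|w_i-w_j|<W$. There are at least two blocks of each kind. Consider the condition
$$(*)\qquad \gamma\neq0\quad\mbox{and}\quad L_B\neq0\ \mbox{ whenever }\#B\geq2.$$

\begin{proposition}
\label{PROP:BOUND}
We have $\max|s_{ij}|=T$. If $(*)$ holds, then for all $i\neq j$
$$|z_{ij}|\geq 1/W,\qquad |w_{ij}|\geq1/Z,\qquad 1/T\leq|s_{ij}|\leq T.$$
\end{proposition}

\begin{proof}
The pairs of indices lying in different $z$-blocks form a connected graph on $\{1,\dots,N\}$. One of its edges must join two different $w$-blocks, and for this pair $|s_{ij}|=T$.

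Assume $(*)$. By \eqref{EQ:SUMS} we have
\begin{equation}
\label{EQ:CENTRE}
\gamma w_i=\sum_{j\neq i}\G_jw_{ij},
\end{equation}
so $|w_i|\leq W$ for all $i$. Let $\delta=|z_{ab}|$ be the smallest of the $|z_{ij}|$, and let $B=\{i\,|\,|z_i-z_a|\leq\delta\}$. From \eqref{EQ:RE} we get
$$\sum_{i\in B}\G_i(z_i-z_a)w_i=L_B+\sum_{i\in B,\ j\notin B}\G_i\G_j\frac{z_i-z_a}{z_{ij}}.$$
Each term of the last sum has absolute value less than $1$, and $L_B$ is a nonzero constant. So the right hand side has absolute value $1$, while the left hand side has absolute value at most $\delta W$. Thus $\delta\geq1/W$. The bound on $|w_{ij}|$ follows by symmetry, and the bound on $|s_{ij}|$ by multiplication.
\end{proof}

\begin{lemma}
\label{LEM:SINGLE}
Assume that $T>1$ and that some $z$-block or $w$-block consists of all the indices but one, say $b$. Then $\gamma_B=0$ for a nonempty set $B$ with $b\notin B$.
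\end{lemma}

\begin{proof}
By symmetry we may assume that it is a $w$-block. Take a $z$-block $B$ not containing $b$, and $i\in B$. In \eqref{EQ:CENTRE} only the term $j=b$ has absolute value $W$, so $|w_i|=W$. By \eqref{EQ:RE},
\begin{equation}
\label{EQ:BLOCK}
\sum_{k\in B}\G_kw_k=\sum_{k\in B,\ j\notin B}\frac{\G_k\G_j}{z_{kj}}.
\end{equation}
The right hand side has absolute value at most $1/Z<W$. The left hand side differs from $\gamma_Bw_i$ by an element of absolute value less than $W$. Hence $\gamma_B=0$.
\end{proof}

\subsection{Proof of Theorem A}

Let $\cQ$ be the space of quadratic forms with rational coefficients which vanish at $\G$. By Proposition \ref{PROP:REL} it contains all the $Q_P$ and it is not zero. We show in two steps that its elements have no common factor in $\bQ[X_1,\dots,X_N]$.

\begin{remark}
\label{REM:FACTOR}
Let $F$ be an irreducible common factor. If a nonzero rational linear form $\ell$ vanishes at $\G$, then $\ell^2\in\cQ$, so $F$ is proportional to $\ell$. If $L_B=0$ with $\#B\geq2$, then $\#B\geq3$. The form $\sum_{i,j\in B,\,i<j}X_iX_j$ has rank $\#B$, so it is irreducible and $F$ is proportional to it.
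\end{remark}

\begin{proposition}
\label{PROP:LINEAR}
The elements of $\cQ$ have no common linear factor.
\end{proposition}

\begin{proof}
Suppose that $F=\sum_{i\in A}a_iX_i$ is such a factor, with all $a_i\neq0$. One of the two linear factors of a nonzero element of $\cQ$ vanishes at $\G$, so $F(\G)=0$ by Remark \ref{REM:FACTOR}. Hence $\#A\geq2$. Let $J$ be the complement of $A$. As $Q_P$ contains no squares, we have $Q_P=F\cdot\sum_{j\in J}b_j(P)X_j$. So $s_{ij}$ is constant for pairs in $A$ and for pairs in $J$, while
$$\ord_P(s_{ij})=a_ib_j(P)\qquad\mbox{for }i\in A,\ j\in J.$$
By Proposition \ref{PROP:REL}$(a)$ we can fix $j\in J$ such that $b_j(P)$ takes both signs as $P$ varies.

Assume that $\#A\geq3$. Two of the $a_i$ have the same sign, and at a suitable $P$ both of the corresponding $s_{ij}$ vanish. Lemma \ref{LEM:ULTRA}$(b)$ gives $a_kb_j(P)=0$ for any third index $k\in A$, a contradiction.

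So we may assume that $A=\{1,2\}$. Since $N\geq3$, condition $(*)$ holds by Remark \ref{REM:FACTOR}. Choose $P$ with $|s_{1j}|<1$. By Proposition \ref{PROP:BOUND} we have $T>1$, $|z_{1j}|<Z$ and $|w_{1j}|<W$. Thus $1$ and $j$ share both a $z$-block and a $w$-block.

The set $J$ lies in a single $z$-block or in a single $w$-block. This is clear if $\#J=1$, and otherwise it follows from Lemma \ref{LEM:ULTRA}$(a)$ with $c=1<ZW$. This block then consists of all the indices but $2$. By Lemma \ref{LEM:SINGLE}, some nonzero linear form $\sum_{i\in B}X_i$ with $2\notin B$ vanishes at $\G$. It is not proportional to $F$, against Remark \ref{REM:FACTOR}.
\end{proof}

\begin{proposition}
\label{PROP:QUADRIC}
The space $\cQ$ is not spanned by an irreducible quadratic form.
\end{proposition}

\begin{proof}
Suppose that it is spanned by the irreducible form $F$. Then $F=\sum_{i<j}k_{ij}X_iX_j$ and $Q_P=e_PF$, where $e_P$ takes both signs by Proposition \ref{PROP:REL}$(a)$. By Remark \ref{REM:FACTOR}, no $\gamma_B$ vanishes.
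\smallskip

{\bf Step 1:} condition $(*)$ holds. Otherwise, by Remark \ref{REM:FACTOR}, there are a set $B$ with $\#B\geq3$ and a point $P$ such that $|s_{ij}|=c>1$ for the pairs in $B$ and $|s_{ij}|=1$ for all the other pairs. By Lemma \ref{LEM:ULTRA}$(b)$, every index belongs to $B$. By part $(a)$ of that lemma, $|z_{ij}|=Z$ for all pairs. Then \eqref{EQ:RE} gives $|w_i|\leq1/Z$ for all $i$, so $c=ZW\leq1$, a contradiction.
\smallskip

{\bf Step 2:} the extreme coefficients of $F$. Proposition \ref{PROP:BOUND} says that
$$\max\ord_P(s_{ij})\leq-\min\ord_P(s_{ij}).$$
Applying this at two points where $e_P$ has opposite signs, we obtain $\max k_{ij}=-\min k_{ij}$. Call this positive number $M$, and let $G_+$ and $G_-$ be the graphs formed by the pairs with $k_{ij}=M$ and with $k_{ij}=-M$.

If $e_P>0$, the edges of $G_+$ are the pairs with $|s_{ij}|=1/T$, that is, with $|z_{ij}|=1/W$ and $|w_{ij}|=1/Z$. These are the smallest possible values, so the ultrametric inequality shows that $G_+$ is transitive: if $ij$ and $jk$ are edges and $i\neq k$, then $ik$ is an edge. A point with $e_P<0$ shows in the same way that $G_-$ is transitive.
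\smallskip

{\bf Step 3:} the contradiction. Fix $P$ with $e_P>0$. Then $T>1$, and the edges of $G_-$ are the pairs which share neither a $z$-block nor a $w$-block. Take an edge $ij$ of $G_+$. It lies in a $z$-block $B$ and in a $w$-block $B'$. An index outside $B\cup B'$ would be joined in $G_-$ to both $i$ and $j$, and $ij$ would be an edge of $G_-$. So $B\cup B'$ contains every index.

As $B$ and $B'$ are proper subsets, both $B\setminus B'$ and $B'\setminus B$ are nonempty. An element of $B'\setminus B$ is joined in $G_-$ to every element of $B\setminus B'$, and $B$ contains no edge of $G_-$. By transitivity $B\setminus B'$ has one element. Thus $B'$ consists of all the indices but one. By Lemma \ref{LEM:SINGLE} the sum of some nonempty set of circulations vanishes, which we have excluded.
\end{proof}

We can now conclude.

\begin{proof}[Proof of Theorem A]
Take a nonzero $Q\in\cQ$. By Propositions \ref{PROP:LINEAR} and \ref{PROP:QUADRIC}, the multiples of an irreducible factor of $Q$ form a proper subspace of $\cQ$. Any $Q'\in\cQ$ outside these (at most two) subspaces is coprime to $Q$. Clearing denominators gives the first claim.

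The set $E\subset(\bC^*)^N$ of those $\G$ for which $\cS_\G$ is infinite is constructible, by Chevalley's theorem. We have just shown that it lies in a countable union of algebraic sets of codimension $2$. Hence its Zariski closure has codimension at least $2$.
\end{proof}


\section{Six and seven vortices}
\label{SEC:3}

In this section we assume that $\gamma_B\neq0$ and $L_B\neq0$ whenever $\#B\geq2$. In particular, $(*)$ holds. Fix $P\in C$. The blocks describe the configuration only at its largest scale, and we now need all the scales.

\begin{definition}
A {\bf scale} is a real number $\lambda>0$ different from all the $|z_{ij}|$ and $1/|w_{ij}|$. At the scale $\lambda$:
\begin{itemize}
\item the {\bf rows} are the classes of the relation $|z_i-z_j|<\lambda$, the {\bf columns} are the classes of the relation $|w_i-w_j|<1/\lambda$, and a {\bf cell} is a nonempty intersection of a row and a column;
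\item a row is {\bf central} if its elements satisfy $|z_i|<\lambda$, and a column is {\bf central} if its elements satisfy $|w_i|<1/\lambda$;
\item a pair of distinct indices is {\bf close} if it lies in a cell, and {\bf far} if it lies neither in a row nor in a column.
\end{itemize}
We denote by $c(\lambda)$ and $f(\lambda)$ the numbers of close pairs and of far pairs.
\end{definition}

There is at most one central row and at most one central column. If $1/W<\lambda<Z$, there are at least two rows and at least two columns.

\begin{lemma}
\label{LEM:SCALE}
The following properties hold:
\begin{enumerate}[(a)]
\item $\displaystyle\sum_{i<j}\log|s_{ij}|=\int_{1/W}^{Z}\big(f(\lambda)-c(\lambda)\big)\frac{d\lambda}{\lambda}$;
\item at any scale, no row meets exactly one non-central column, and no column meets exactly one non-central row.
\end{enumerate}
\end{lemma}

\begin{proof}
The pair $ij$ is far when $1/|w_{ij}|<\lambda<|z_{ij}|$ and close when $|z_{ij}|<\lambda<1/|w_{ij}|$. Both $|z_{ij}|$ and $1/|w_{ij}|$ belong to $[1/W,Z]$ by Proposition \ref{PROP:BOUND}. So the pair contributes $\log|s_{ij}|$ to the integral, which proves $(a)$.

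Equation \eqref{EQ:BLOCK} holds for any set $B$. When $B$ is a row it gives
\begin{equation}
\label{EQ:ROW}
\Big|\sum_{k\in B}\G_kw_k\Big|<1/\lambda.
\end{equation}
Suppose that $B$ meets exactly one non-central column, in the cell $D$, and take $i\in D$. Then \eqref{EQ:ROW} gives $|\gamma_Dw_i|<1/\lambda\leq|w_i|$, so $\gamma_D=0$. This is excluded. The statement on columns follows by symmetry.
\end{proof}

\begin{proposition}
\label{PROP:COUNT}
Let $N\leq7$. If $N=7$, assume that no relation $(\G_1+\G_2+\G_3+\G_4)\G_5=\G_6\G_7$ holds after a permutation of the indices. Then $f(\lambda)>c(\lambda)$ for every scale with $1/W<\lambda<Z$.
\end{proposition}

\begin{proof}
If there are at least $r$ cells, then $c(\lambda)\leq\binom{N-r+1}{2}$. Consider the bipartite graph whose vertices are the non-central rows and columns and whose edges are the cells in which they meet.

Assume first that this graph has an edge. By Lemma \ref{LEM:SCALE}$(b)$ it has no vertex of degree $1$, so it contains a cycle, of length $4$ or $6$. A cycle of length $6$ gives $f(\lambda)\geq9$ and $c(\lambda)\leq1$.

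Given a cycle of length $4$, choose an index in each of its cells. These four indices contain two far pairs, and every other index is far from at least one of them. Hence $f(\lambda)\geq N-2$. For $N\leq6$ this exceeds $\binom{N-3}{2}\geq c(\lambda)$. For $N=7$ we are done unless $c(\lambda)\geq5$. In that case there are exactly four cells, of sizes $4,1,1,1$. We can number the indices so that the rows are $\{1,2,3,4,6\}$ and $\{5,7\}$, and the columns are $\{1,2,3,4,7\}$ and $\{5,6\}$. By \eqref{EQ:ROW}, both
$$(\G_1+\G_2+\G_3+\G_4)w_1+\G_6w_5\qquad\mbox{and}\qquad\G_7w_1+\G_5w_5$$
have absolute value less than $1/\lambda$. As $|w_1|\geq1/\lambda$, the determinant of the coefficients is zero. This is the excluded relation.

Assume now that the graph has no edges. There is a non-central column, and it must lie in a central row. By Lemma \ref{LEM:SCALE}$(b)$ this row meets at least two non-central columns. In the same way there is a central column, and it meets at least two non-central rows. We have found four cells. Let $p$ be the number of indices outside the central column and $q$ the number of indices outside the central row. Then $p,q\geq2$ and $f(\lambda)\geq pq\geq4$. If $N\leq6$, or if there is a fifth cell, then $c(\lambda)\leq3$. Otherwise $p+q=7$, so $f(\lambda)\geq10$ while $c(\lambda)\leq6$.
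\end{proof}

\subsection{Proof of Theorem B}

Assume, by contradiction, that $\cS_\G$ is infinite, and consider the rational function $\prod_{i<j}s_{ij}$ on $C$. At a point where $T=1$, all the $s_{ij}$ have order $0$ by Proposition \ref{PROP:BOUND}. At any other point $T>1$, and the product has a pole by Lemma \ref{LEM:SCALE}$(a)$ and Proposition \ref{PROP:COUNT}. So the product has no zeros. Therefore it has no poles either, and $T=1$ at every point. Then all the $Q_P$ vanish, against Proposition \ref{PROP:REL}$(a)$.\qed


\section{The number of relative equilibria}
\label{SEC:4}

We no longer assume that $\cS_\G$ is infinite. Suppose that $\gamma\neq0$, let $V=\{z\in\bC^N\,|\,\sum\G_iz_i=0\}$ and put $I(z,w)=\sum\G_iz_iw_i$. The variety
$$Y=\Big\{([z],[w])\in\bP(V)\times\bP(V)\ \Big|\ I(z,w)\prod_{i<j}s_{ij}\neq0\Big\}$$
is smooth and affine, of dimension $2N-4$. The functions $y_{ij}=s_{ij}/I$ are units on $Y$.

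\begin{proposition}
\label{PROP:CHI}
Assume that $\gamma\neq0$ and that the products $\G_i\G_j$, $i<j$, are linearly independent over $\bQ$. Then $\cS_\G$ is finite and its length is the topological Euler characteristic $\chi(Y)$.
\end{proposition}

\begin{proof}
Write the points of $U$ as $z=z'+\zeta\mathbf 1$ and $w=w'+\eta\mathbf 1$, with $z',w'\in V$ and $\mathbf 1=(1,\dots,1)$, and set $u=I(z',w')$. At the points of $\cS_\G$ we have $u=L\neq0$ by \eqref{EQ:SUMS}. The map $([z'],[w'],u,\zeta,\eta)$ identifies the open set $\{u\neq0\}$ of $U$ with $Y\times\bC^*\times\bC^2$, and there
$$\Phi=\sum_{i<j}\G_i\G_j\log y_{ij}+(L\log u-u)-\gamma\zeta\eta.$$
Each of the last two summands has a single critical point, which is non-degenerate. By Remark \ref{REM:CRIT}, $\cS_\G$ is thus isomorphic to the zero scheme of the form
$$\alpha=\sum_{i<j}\G_i\G_j\,\frac{dy_{ij}}{y_{ij}}\qquad\mbox{on }Y.$$

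Choose a smooth projective compactification $\bar Y$ whose boundary $D$ is a simple normal crossing divisor. We claim that along each component $D_0$ of $D$ some $y_{ij}$ has nonzero order. Normalize the points of $Y$ by $z_{12}=w_{12}=1$. The coordinate ring of $Y$ is then generated by the $z_{ij}^{\pm1}$, the $w_{ij}^{\pm1}$ and $y_{12}=1/I$. If all the $y_{ij}$ had order $0$ along $D_0$, so would the $s_{ij}=y_{ij}/y_{12}$, and hence all these generators by Lemma \ref{LEM:ULTRA}$(a)$. The valuation $\ord_{D_0}$ would have its centre in $Y$, which is absurd.

By linear independence, the residue $\sum\G_i\G_j\ord_{D_0}(y_{ij})$ of $\alpha$ along $D_0$ is a nonzero constant. So $\alpha$, as a section of $\Omega^1_{\bar Y}(\log D)$, has no zeros on $D$. Its zero scheme is both projective and affine, hence finite, and its length is the top Chern number of $\Omega^1_{\bar Y}(\log D)$. By the logarithmic Gauss--Bonnet formula (see \cite{Sil96,Huh13}) this number is $(-1)^{\dim Y}\chi(Y)=\chi(Y)$.
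\end{proof}

For $\sigma,\tau\in\mathfrak S_N$, let $M(\sigma,\tau)$ be the matrix with rows indexed by the cycles $B$ of $\sigma$, columns indexed by the cycles $B'$ of $\tau$, and entries $\sum_{i\in B\cap B'}\G_i$.

\begin{proposition}
\label{PROP:EULER}
If $\gamma\neq0$, then $\chi(Y)=\sum_{\sigma,\tau}\sgn(\sigma\tau)\rk M(\sigma,\tau)$.
\end{proposition}

\begin{proof}
Let $V^\sigma$ be the space of vectors of $V$ which are constant on the cycles of $\sigma$. The sum of the signs of the permutations fixing a vector is $1$ if its coordinates are distinct, and $0$ otherwise. By additivity of the Euler characteristic,
$$\chi(Y)=\sum_{\sigma,\tau}\sgn(\sigma\tau)\,\chi(Y_{\sigma,\tau}),\qquad Y_{\sigma,\tau}=\big(\bP(V^\sigma)\times\bP(V^\tau)\big)\cap\{I\neq0\}.$$
Let $K\subseteq V^\sigma$ be the left kernel of $I$ on $V^\sigma\times V^\tau$. The first projection makes $Y_{\sigma,\tau}$ a bundle of affine spaces over $\bP(V^\sigma)\setminus\bP(K)$. So $\chi(Y_{\sigma,\tau})=\dim V^\sigma-\dim K$ is the rank of $I$ on $V^\sigma\times V^\tau$.

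The matrix $M(\sigma,\tau)$ represents $I$ on $(V^\sigma\oplus\bC\mathbf 1)\times(V^\tau\oplus\bC\mathbf 1)$. The vector $\mathbf 1$ is orthogonal to $V$ and $I(\mathbf 1,\mathbf 1)=\gamma\neq0$, so $\chi(Y_{\sigma,\tau})=\rk M(\sigma,\tau)-1$. The claim follows because $\sum\sgn(\sigma\tau)=0$.
\end{proof}

\subsection{Proof of Theorem C}

Assume first that the $\G_i$ are algebraically independent over $\bQ$. The nonzero entries of $M(\sigma,\tau)$ are sums over disjoint sets of indices, so they are algebraically independent too. The rank of this matrix is then the largest number of nonzero entries in distinct rows and columns, which is $m(\sigma,\tau)$. By Propositions \ref{PROP:CHI} and \ref{PROP:EULER}, $\cS_\G$ has length $\nu_N$. The family of the schemes $\cS_\G$ is of finite type and defined over $\bQ$, so the same holds on a dense Zariski open set.

Now let $\G\in(\bC^*)^N$ be arbitrary. By Remark \ref{REM:CRIT}, $\cS_\G$ is locally defined in $U$ by $\dim U$ equations. Hence each of its isolated points persists under a small perturbation of $\G$. Algebraically independent circulations are dense, so there are at most $\nu_N$ isolated points.\qed

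\begin{example}
Let $n(\sigma)$ be the number of cycles of $\sigma$ and write $m(\sigma,\tau)=\min(n(\sigma),n(\tau))-\delta(\sigma,\tau)$. Then
$$\nu_N=\sum_{k\geq1}\Big(\sum_{n(\sigma)\geq k}\sgn\sigma\Big)^2-\sum_{\sigma,\tau}\sgn(\sigma\tau)\,\delta(\sigma,\tau).$$
The first sum equals $5$, $62$ and $1334$ for $N=3,4,5$.

For the second, regard the indices as the edges of a bipartite multigraph whose vertices are the cycles of $\sigma$ and of $\tau$. The signed number of pairs $(\sigma,\tau)$ with a given graph is $\prod_v(-1)^{d_v-1}(d_v-1)!$, where the $d_v$ are the degrees. We have $\delta>0$ exactly when no matching covers either side, and this does not happen for $N=3$.

For $N=4$ it happens when the graph consists of two paths of length $2$ with centres on opposite sides. These graphs contribute $6$. For $N=5$ we must add to such a graph an isolated edge, a pendant edge at a centre, a parallel edge, or an edge joining the centres. In all four cases $\delta=1$, and the contributions are $30$, $-40$, $120$ and $120$. Therefore
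$$\nu_3=5,\qquad\nu_4=62-6=56,\qquad\nu_5=1334-230=1104.$$
\end{example}


\section{The Roberts rhombus}
\label{SEC:5}

The continuum of \cite{Rob99} consists of four equal vortices at the vertices of a rhombus and a fifth one at its centre. Take $\G=(2,2,2,2,-1)$ and
$$z=(a,\,-a,\,\sqrt{-1}\,b,\,-\sqrt{-1}\,b,\,0),\qquad w=(a,\,-a,\,-\sqrt{-1}\,b,\,\sqrt{-1}\,b,\,0).$$
Equations \eqref{EQ:RE} hold whenever $a^2+b^2=4$ and $ab\neq0$. The four sides have $s_{ij}=4$, while
$$s_{12}=4a^2,\qquad s_{15}=s_{25}=a^2,\qquad s_{34}=4b^2,\qquad s_{35}=s_{45}=b^2.$$
Set
$$F_1=X_1X_2+X_1X_5+X_2X_5,\qquad F_2=X_3X_4+X_3X_5+X_4X_5.$$
On the conic $a^2+b^2=4$, the form $Q_P$ equals $2F_1$ where $a=0$, it equals $2F_2$ where $b=0$, and it equals $-F_1-F_2$ at the two points at infinity. The forms $F_1$ and $F_2$ are coprime and vanish at $\G$, as Theorem A requires.

No sum $\gamma_B$ vanishes in this example, whereas $L_{\{1,2,5\}}=0$. So the hypothesis on the $L_B$ cannot be dropped from Theorem B. It is also needed in Proposition \ref{PROP:BOUND}, since at a point with $a=0$ we have $T=1$ and $|s_{12}|<1$.

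\end{document}
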